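\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\MF}{\mathrm{MaxFlow}}
\newcommand{\Reach}{\mathrm{Reach}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\one}{\mathbf{1}}

\title{Directed Cactus Representations in Polylogarithmic Max-flow\\ via Universal Arborescences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
All minimum cuts of an undirected graph fit into a cactus, which can be built with polylogarithmically many maximum flows, even for Steiner cuts and hypergraphs [He, Huang and Saranurak, SODA'24]. A directed graph can have exponentially many minimum cuts, and the best known construction of a compact representation takes $\Ot(mn)$ time [Gabow, FOCS'91, TALG'16]. This bound has stood although a \emph{single} directed minimum cut can now be found in almost-linear time [Fleischmann, Li, Saranurak and Wang, 2026].

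We represent \emph{all} minimum cuts of a weighted directed graph in $O(m+n\log n)$ space using polylogarithmically many maximum flows. If $\lambda$ is the minimum cut value, this gives almost-linear time algorithms for the $(\lambda+1)$-edge-connected components, for the set of arcs that lie in minimum cuts, and for the optimal value of $+1$-augmentation. It also lists the minimum cuts with near-linear delay. Under SETH, the result extends neither to Steiner cuts nor to components at thresholds up to $(1+\epsilon)\lambda$.

The construction rests on a \emph{universal arborescence}: one spanning arborescence that enters every minimum cut avoiding the root exactly once. We show that the sampler of Fleischmann et al.\ produces one, and that a single further maximum flow then displays all the cuts.
\end{abstract}

\section{Introduction}

Let $G=(V,E,w)$ be a strongly connected directed graph with $n$ vertices, $m$ arcs and polynomially bounded positive integer weights. For $X\subseteq V$, let $\rho(X)$ be the total weight of the arcs entering $X$. The \emph{connectivity} $\lambda$ is the least value of $\rho(X)$ over $\emptyset\ne X\subsetneq V$, and a set attaining it is a \emph{mincut}.

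Many problems depend on the whole family of mincuts. A set of new arcs raises the connectivity only if it enters every mincut. Two vertices are $(\lambda+1)$-edge-connected only if no mincut separates them. In undirected graphs such questions are answered with the cactus of Dinitz, Karzanov and Lomonosov~\cite{DKL76}. Karger and Panigrahi~\cite{KP09} construct it in near-linear time. He, Huang and Saranurak~\cite{HHS24} construct its Steiner and hypergraph versions with polylogarithmically many max-flows. All of these constructions use the symmetry of the cut function, and \cite{HHS24} closes by asking about cut problems outside the symmetric submodular setting. We treat the most basic such problem, directed cuts.

\paragraph{Representing directed mincuts.}
A directed graph may have $2^{\Omega(n)}$ mincuts, so an ordinary cactus cannot describe them. The right model is the representation of Picard and Queyranne~\cite{PQ80}, in which the minimum $(s,t)$-cuts are the closed sets of a residual graph. Gabow~\cite{Gab91,Gab16} extended it to global mincuts with his minset poset. He showed that this poset specializes to a form of the cactus in undirected graphs, and he used it for connectivity augmentation.

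\paragraph{Fast algorithms.}
Gabow builds the poset of a weighted directed graph in $O(nm\log(n^2/m))$ time, which matches the Hao--Orlin algorithm for one mincut~\cite{HO94}. For unweighted graphs he finds the nodes of the poset in $O(m+\lambda^2n\log(n/\lambda))$ time. Finding one mincut has since become much faster. Cen et al.~\cite{CLN21} reduced it to finding an arborescence that enters some mincut once. Fleischmann, Li, Saranurak and Wang~\cite{FLSW26} showed how to sample such an arborescence with max-flows of total size $\Ot(m)$. To our knowledge, the bound for all mincuts has not been improved.

\subsection{Our Results}

Fix a root $r$, and let $\M_r(G)$ be the family of mincuts that avoid $r$. The remaining mincuts are the complements of the members of $\M_r(G^{\rev})$, where $G^{\rev}$ is $G$ with all arcs reversed. So it suffices to represent $\M_r$.

Our representation, a \emph{directed cactus}, consists of a spanning arborescence $T$ and a directed graph $D$. Every member of $\M_r(G)$ is a subtree of $T$. The closed sets of $D$ correspond exactly to the subforests of $T$ whose components are all in $\M_r(G)$ (Definition~\ref{def:cactus}).

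Let $\MF(m)$ be the time for a maximum flow on $m$ arcs with polynomially bounded integer capacities. We assume that it is superadditive and at least $m$.

\begin{theorem}\label{thm:main}
There is a Monte Carlo algorithm that, with high probability, computes a directed cactus of size $O(m+n\log n)$ in $\Ot(\MF(\Ot(m)))$ time. If $\lambda$ is given, it makes only $O(\log n)$ max-flow calls.
\end{theorem}

The running time is $m^{1+o(1)}$ by~\cite{BCK23}, and $\Ot(m)$ in expectation with the recent max-flow algorithm of~\cite{NL26}. The following applications are proved in Appendix~\ref{sec:app}.

\begin{corollary}\label{cor:static}
Within the time of Theorem~\ref{thm:main}, and with high probability, one can
\begin{enumerate}
\item compute the $(\lambda+1)$-edge-connected components of $G$;
\item find all arcs that enter some mincut;
\item compute the minimum number of unit arcs whose addition raises the connectivity to $\lambda+1$;
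\item prepare to list all mincuts, each exactly once, with delay $O(m+n\log n)$.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor:inc}
The connectivity of a directed multigraph on $n$ vertices can be maintained with high probability under $m\le\mathrm{poly}(n)$ arc insertions in total time $\Ot((\lambda+1)\,\MF(\Ot(m+n)))$. Here $\lambda$ is the final connectivity.
\end{corollary}

In undirected graphs, the cactus extends to Steiner cuts, and connectivity classes can be found quickly for every threshold. The next theorem shows that neither extension is available in directed graphs, under standard hypotheses.

\begin{theorem}\label{thm:limits}
Fix $\delta,\epsilon>0$.
\begin{enumerate}
\item Some graphs with $m$ arcs require $\Omega(m)$ bits in any representation of their mincuts.
\item Under randomized SETH, none of the following can be computed in $O(m^{2-\delta})$ time in directed graphs: the Steiner mincut value of a terminal set; the isolating mincut values of a terminal set; the $k$-edge-connected components for a given $k\le(1+\epsilon)\lambda$.
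\item Under the OMv conjecture, the connectivity cannot be maintained under $m$ insertions in total time $\Ot((m+n)(\lambda+1)^{1-\delta})$.
\end{enumerate}
\end{theorem}

\paragraph{Scope.}
We do not settle the question of \cite{HHS24} for general bisubmodular functions, and our results do not cover vertex cuts. The sampler and the flow network that we use are due to~\cite{FLSW26}. What we add is that one sampled tree can serve all mincuts at once, and that the residual graph of this network then represents exactly the mincuts.

\subsection{Techniques}

\paragraph{First barrier: isolating cuts fail.}
The algorithms of \cite{HHS24} are built on isolating mincuts~\cite{LP20}, whose total size is controlled by posi-modularity. Directed cut functions are not posi-modular. By Theorem~\ref{thm:limits}, even the values of directed isolating mincuts are hard to compute.

\paragraph{Second barrier: too many cuts.}
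The analysis in \cite{FLSW26} shows that a sampled arborescence enters a fixed mincut once with probability above $1/2$. In an undirected graph, $O(\log n)$ repetitions would cover all $O(n^2)$ mincuts. In a directed graph the same union bound asks for $\Omega(n)$ repetitions.

\paragraph{Our tool: universal arborescences.}
We run the sampler with the exact value of $\lambda$ in place of an estimate. The failure probability for a fixed mincut then halves in every round. Moreover, ``entering a cut once'' is a linear condition on the tree. It is therefore enough to satisfy it on a linear basis of the mincuts, which has at most $m$ members. After $O(\log n)$ rounds, one tree is good for all mincuts.

\paragraph{A cactus from one more flow.}
Once every mincut is a subtree of $T$, we solve one transportation problem. Each vertex sends $\lambda$ units through its entering arcs, and each tree arc absorbs $\lambda$ units from the arcs whose fundamental cycles contain it. For a subforest of $T$, the corresponding network cut exceeds the flow value by exactly $\sum_C(\rho(C)-\lambda)$, summed over the components $C$. The Picard--Queyranne representation of this one network thus contains all global mincuts. Fundamental cycles play a similar role in Gabow's labelling algorithm~\cite{Gab91}, which works with $\lambda$ disjoint spanning trees. Here one tree suffices.

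\section{Preliminaries}

We assume that $G$ has no loops. Parallel arcs may be merged. Let $\chi_X\in\{0,1\}^E$ be the indicator vector of the arcs entering $X$, so that $\rho(X)=w\cdot\chi_X$. The vertices $u$ and $v$ are \emph{$k$-edge-connected} if $\rho(X)\ge k$ for every $X$ that contains exactly one of them. This is an equivalence relation, and its classes are the \emph{$k$-edge-connected components}.

An \emph{arborescence} is a spanning tree of $G$ directed away from $r$. For $v\ne r$, we write $p(v)$ for the parent of $v$ and $\tau_v$ for the tree arc $(p(v),v)$. The number of arcs of an arborescence $T$ that enter $X$ is $\one_T\cdot\chi_X$. If $\emptyset\neq X\subseteq V-r$, this number equals the number of components of $T[X]$, so it is at least $1$.

We use the following results.

\begin{theorem}[Edmonds~\cite{Edm73}]\label{thm:edmonds}
If $\rho(X)\ge k$ for all $\emptyset\ne X\subseteq V-r$, then there are $k$ arborescences that together use each arc $e$ at most $w_e$ times.
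\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{FLSW26}}]\label{thm:value}
The value $\lambda$ can be computed with high probability using max-flows on graphs of total size $\Ot(m)$, and $\Ot(m)$ further time.
\end{theorem}

\begin{lemma}[{Marginal Contraction~\cite[Section 2]{FLSW26}}]\label{lem:contract}
Let $q\in\mathbb{R}^E_{\ge0}$ be coordinatewise at least some convex combination of indicator vectors of arborescences. Given $q$ and an arborescence $T$, one can sample an arborescence $T'$ with
\[\mathbb{E}[\one_{T'}\mid T]\le(\one_T+q)/2 ,\]
using one max-flow on a graph of size $\Ot(m)$ and $\Ot(m)$ further time.
\end{lemma}

\begin{lemma}[\cite{PQ80}]\label{lem:pq}
Fix a maximum $(s,t)$-flow. A set that contains $s$ and avoids $t$ is the source side of a minimum $(s,t)$-cut if and only if no residual arc leaves it.
\end{lemma}

\paragraph{Directed cactus.}
A \emph{mincut forest} of an arborescence $T$ is a subgraph $(A,F)$ of $T-r$ such that the vertex set $C$ of each component has $\rho(C)=\lambda$. The empty forest is allowed.

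Let $D$ be a directed graph whose nodes include the vertices and the arcs of $T$. A set $Z$ of nodes is \emph{closed} if $r\notin Z$ and no arc of $D$ leaves $Z$. Its \emph{trace} is the pair $(Z\cap V,\,Z\cap E(T))$.

\begin{definition}[Directed Cactus]\label{def:cactus}
The pair $(T,D)$ is a \emph{directed cactus} of $(G,r)$ if
\begin{enumerate}
\item $T[X]$ is connected for every $X\in\M_r(G)$, and
\item the traces of the closed sets of $D$ are exactly the mincut forests of $T$.
\end{enumerate}
\end{definition}

Thus a nonempty set $X\subseteq V-r$ is a mincut if and only if $T[X]$ is connected and is the trace of a closed set.

\section{Universal Arborescences}\label{sec:universal}

An arborescence is \emph{universal} if exactly one of its arcs enters each $X\in\M_r(G)$. This is the first condition of Definition~\ref{def:cactus}. Every tree in Edmonds' packing with $k=\lambda$ is universal, but we will not compute a packing.

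\begin{theorem}\label{thm:universal}
Given $\lambda$ and a constant $c$, one can compute an arborescence that is universal with probability at least $1-n^{-c}$. The algorithm uses $O(\log n)$ max-flows on graphs of size $\Ot(m)$, and $\Ot(m)$ further time.
\end{theorem}

\paragraph{Key insight.}
Universality is decided by few cuts, however many mincuts there are. This is an instance of the standard fact that a face of a polyhedron in $\mathbb{R}^m$ is defined by at most $m$ of its tight constraints.

\begin{lemma}[Few Cuts Decide]\label{lem:basis}
There is a family $\mathcal{B}\subseteq\M_r(G)$ with $|\mathcal{B}|\le m$ such that any arborescence entering each member of $\mathcal{B}$ once is universal.
\end{lemma}

\begin{proof}
Choose $\mathcal{B}$ so that $\{\chi_B:B\in\mathcal{B}\}$ is a basis of the span of $\{\chi_X:X\in\M_r(G)\}$. Let $X\in\M_r(G)$ and write $\chi_X=\sum_Ba_B\chi_B$. Taking the inner product with $w$ gives $\lambda=\lambda\sum_Ba_B$, so $\sum_Ba_B=1$. If $\one_T\cdot\chi_B=1$ for all $B\in\mathcal{B}$, then $\one_T\cdot\chi_X=\sum_Ba_B=1$.
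\end{proof}

The family $\mathcal{B}$ is used only in the analysis.

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Put $q=w/\lambda$. The average of the $\lambda$ arborescences from Theorem~\ref{thm:edmonds} is at most $q$, so Lemma~\ref{lem:contract} applies. Start from any arborescence $T_0$, and obtain $T_{i+1}$ from $T_i$ by that lemma. Return $T_h$ for $h=\lceil\log_2(mn^{c+1})\rceil$.

By induction, $\mathbb{E}[\one_{T_i}]\le q+2^{-i}\one_{T_0}$. For $B\in\mathcal{B}$ we have $q\cdot\chi_B=1$ exactly. Hence the nonnegative integer $\one_{T_h}\cdot\chi_B-1$ has expectation at most $2^{-h}n$, and it is nonzero with probability at most $2^{-h}n$. A union bound over $\mathcal{B}$, together with Lemma~\ref{lem:basis}, shows that $T_h$ fails to be universal with probability at most $2^{-h}mn\le n^{-c}$.
\end{proof}

\section{Directed Cactus Construction}\label{sec:cactus}

We now construct $D$ from an arborescence $T$. Sections~\ref{sec:network} and~\ref{sec:closed} use only that $\lambda\ge1$ and that $\rho(X)\ge\lambda$ for all nonempty $X\subseteq V-r$. They allow parallel arcs, and they do not need $T$ to be universal.

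\subsection{The Network}\label{sec:network}

Arcs entering $r$ enter no subset of $V-r$, so we ignore them. For any other arc $e=(u,v)$, let $P(e)$ be the set of tree arcs on the undirected path between $u$ and $v$ in $T$. The network below is that of \cite[Section 4]{FLSW26}, scaled by $\lambda$, with tree paths encoded by a doubling table.

\paragraph{Nodes.}
Besides a source $s$ and a sink $t$, the network has a set $Q$ of inner nodes of three kinds.
\begin{itemize}
\item Every vertex $v\in V-r$ is a node.
\item For every $v$ and every $j\ge0$ with $2^j\le\mathrm{depth}(v)$, there is a node $\sigma(v,j)$. Its \emph{span} consists of the first $2^j$ tree arcs on the path from $v$ to $r$. We identify $\sigma(v,0)$ with the tree arc $\tau_v$.
\item For every arc $e$, there is a node $y_e$ whose span is $P(e)$.
\end{itemize}

\paragraph{Arcs.}
There are three kinds of finite arcs:
\begin{itemize}
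\item $s\to v$, of capacity $\lambda$, for each $v\ne r$;
\item $v\to y_e$, of capacity $w_e$, for each arc $e$ with head $v$;
\item $\tau_v\to t$, of capacity $\lambda$, for each $v\neq r$.
\end{itemize}
All other arcs are infinite, and capacity $\lambda n$ suffices for them. For $j\ge1$, the node $\sigma(v,j)$ has arcs to the two nodes of level $j-1$ that span its two halves. The path $P(e)$ consists of at most two vertical paths. A vertical path of length $\ell$ is the union of two possibly overlapping spans of level $\lfloor\log_2\ell\rfloor$. The node $y_e$ has arcs to these at most four nodes.

The network has $O(m+n\log n)$ arcs and is built in $O(m\log n)$ time. Along an infinite arc the span can only shrink. The tree arcs reachable from a node along infinite arcs are exactly those in its span.

Let $Z\subseteq Q$ be a set that no infinite arc leaves. Write $A=Z\cap V$ and $F=Z\cap E(T)$, and let $\mathrm{cap}(Z)$ be the capacity of the cut with source side $\{s\}\cup Z$. Then
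\begin{equation}\label{eq:cap}
\mathrm{cap}(Z)-\lambda(n-1)=w(E_Z)-\lambda(|A|-|F|),
\qquad E_Z=\{e:\mathrm{head}(e)\in A,\ y_e\notin Z\}.
\end{equation}
We will use one observation twice:
\begin{itemize}
\item[$(\ast)$] If $C\subseteq A$ is a component of $(V,F)$, then every arc entering $C$ belongs to $E_Z$.
\end{itemize}
Indeed, the ends of such an arc $e$ lie in different components, so $P(e)\not\subseteq F$ and therefore $y_e\notin Z$.

The next lemma is the feasibility claim of~\cite{FLSW26}. We include a direct proof.

\begin{lemma}\label{lem:feasible}
The maximum flow value is $\lambda(n-1)$. Hence every maximum flow saturates all arcs at $s$ and at $t$.
\end{lemma}

\begin{proof}
The arcs leaving $s$ have total capacity $\lambda(n-1)$, and so do the arcs entering $t$. Consider any $Z$ that no infinite arc leaves. The forest $(V,F)$ has $n-|F|$ components, and at most $n-|A|$ of them meet $V\setminus A$. So at least $|A|-|F|$ components lie inside $A$. Each of these avoids $r$ and is entered by weight at least $\lambda$. By $(\ast)$, $w(E_Z)\ge\lambda(|A|-|F|)$. Now \eqref{eq:cap} gives $\mathrm{cap}(Z)\ge\lambda(n-1)$.
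\end{proof}

\subsection{Closed Sets Are Mincut Forests}\label{sec:closed}

Compute any maximum flow. The graph $D$ has node set $Q\cup\{r\}$ and contains
\begin{itemize}
\item all residual arcs between nodes of $Q$, and
\item the \emph{endpoint arcs} $\tau_v\to v$ and $\tau_v\to p(v)$, for each $v\ne r$.
\end{itemize}

\begin{lemma}[Representation]\label{lem:rep}
The traces of the closed sets of $D$ are exactly the mincut forests of $T$. Moreover, let $Z$ be closed, let $C$ be a component of its trace, and let $e=(u,v)$ be an arc with $v\in C$. Then $y_e\in Z$ if and only if $u\in C$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:feasible}, no residual arc leaves $s$ or enters $t$. So by Lemma~\ref{lem:pq}, a set $Z\subseteq Q$ is closed if and only if both of the following hold:
\begin{enumerate}
\item[(a)] no infinite arc leaves $Z$, and $\mathrm{cap}(Z)=\lambda(n-1)$;
\item[(b)] both ends of every tree arc in $Z$ belong to $Z$.
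\end{enumerate}

Suppose that $Z$ is closed. By (b), its trace $(A,F)$ is a subforest of $T-r$, and it has $|A|-|F|$ components. By (a), \eqref{eq:cap} and $(\ast)$,
\[
0=w(E_Z)-\lambda(|A|-|F|)\ \ge\ \sum_C(\rho(C)-\lambda)\ \ge\ 0 ,
\]
where $C$ ranges over these components. Every term of the sum is nonnegative, so $\rho(C)=\lambda$ for every $C$. Equality also shows that $E_Z$ consists only of arcs that enter a component, because weights are positive. Together with $(\ast)$, this proves the last assertion.

Conversely, let $(A,F)$ be a mincut forest. Let $Z$ consist of $A$ and all nodes whose span is contained in $F$. Then $Z$ has trace $(A,F)$, no infinite arc leaves it, and (b) holds. Consider an arc $e=(u,v)$ whose head lies in a component $C$. We have $P(e)\subseteq F$ exactly when $u\in C$. So $E_Z$ is the set of arcs entering components, and $w(E_Z)=\lambda(|A|-|F|)$. By \eqref{eq:cap}, condition (a) holds, and $Z$ is closed.
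\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Compute $\lambda$ by Theorem~\ref{thm:value} and an arborescence $T$ by Theorem~\ref{thm:universal}. Then construct $D$ with one more max-flow. With high probability $\lambda$ is correct and $T$ is universal, which gives the first condition of Definition~\ref{def:cactus}. Lemma~\ref{lem:rep} gives the second. The size and time bounds follow from Theorems~\ref{thm:value} and~\ref{thm:universal} and from the size of the network.
\end{proof}

\subsection{Reading the Cactus}

Let $(T,D)$ be a directed cactus, and let $\Reach(x)$ be the set of nodes reachable from $x$ in $D$. Call $x$ \emph{live} if $r\notin\Reach(x)$. We say that a set $X\subseteq V$ contains a tree arc if it contains both of its ends.

\begin{lemma}\label{lem:reach}
Let $x$ be a vertex or an arc of $T$. Some member of $\M_r(G)$ contains $x$ if and only if $x$ is live. In that case there is a unique smallest such member $M(x)$, and the trace of $\Reach(x)$ is the tree $T[M(x)]$.
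\end{lemma}

\begin{proof}
Suppose that $X\in\M_r(G)$ contains $x$. Then $T[X]$ is the trace of a closed set containing $x$. So $x$ is live, and the trace of $\Reach(x)$ lies inside $T[X]$.

Suppose that $x$ is live. Then $\Reach(x)$ is closed, so the component $C$ of its trace that contains $x$ is a mincut. The first paragraph, applied with $X=C$, shows that the trace equals $T[C]$. Applied with any other $X$, it shows that $C\subseteq X$.
\end{proof}

\begin{lemma}\label{lem:extreme}
The minimal members of $\M_r(G)$ are pairwise disjoint, and so are the maximal members. Both families can be computed from $(T,D)$ in $O(m+n\log n)$ time.
\end{lemma}

\begin{proof}
A minimal member equals $M(v)$ for each of its vertices $v$, so distinct minimal members are disjoint. By Lemma~\ref{lem:reach}, $M(v)$ is minimal exactly when all vertices of $G$ in $\Reach(v)$ lie in the strongly connected component of $v$ in $D$. One pass over the condensation of $D$ finds these components.

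The live nodes form a closed set that contains every closed set. The components of its trace are disjoint mincuts. Every $T[X]$ with $X\in\M_r(G)$ is connected, so it lies in one of them. Hence these components are the maximal members.
\end{proof}

\section{Limits of Directed Cactus Representations}

This section proves Theorem~\ref{thm:limits}. The second part follows the pattern of known lower bounds for directed max-flow problems~\cite{KT18}. The third adapts Dahlgaard's lower bound for incremental flows~\cite{Dah16}.

\paragraph{Size.}
Take vertices $r$ and $c$ and two sets $L,R$ of $k$ vertices each. Add the arc $r\to c$ with weight $1$. Add arcs of weight $2$ from $c$ to every vertex of $L\cup R$, and from every vertex other than $r$ to $r$. Finally, add an arbitrary set of unit arcs from $L$ to $R$.

Here $\lambda=1$. The mincuts are the sets that contain $c$, avoid $r$, and are entered by no arc from $L$ to $R$. There are at least $2^k$ of them. The smallest mincut containing $v\in R$ reveals the in-neighbors of $v$ in $L$. So the $2^{k^2}$ graphs obtained in this way, each with $O(k^2)$ arcs, have different families of mincuts.

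\paragraph{Steiner cuts, isolating cuts and higher thresholds.}
Let $A,B\subseteq\{0,1\}^d$ have $N$ vectors each, with $d=\lceil\log^2N\rceil$. Under randomized SETH, deciding whether some $a\in A$ and $b\in B$ are orthogonal takes $N^{2-o(1)}$ time~\cite{Wil05}. Let $n_a$ be the number of $b\in B$ that are not orthogonal to $a$. The question is whether $n_a<N$ for some $a$.

Put $\ell=\lceil N/\epsilon\rceil$ and $K=\ell+N$. The graph $G_0$ has vertex set $\{r\}\cup B\cup[d]\cup A$. It has a unit arc $r\to b$ for each $b\in B$, and the following arcs of weight $K$:
\begin{itemize}
\item $b\to i$ whenever $b_i=1$;
\item $i\to a$ whenever $a_i=1$;
\item $x\to r$ for each $x\ne r$.
\end{itemize}
So $G_0$ has $O(Nd)$ arcs.

There is a flow of value $n_a$ from $r$ to $a$. The set consisting of $a$, its coordinates and the vectors not orthogonal to it is entered by weight exactly $n_a$. Take $A\cup\{r\}$ as the terminal set. The least value of $\rho(X)$ over sets whose only terminal is $a$, which is the isolating mincut value of $a$, is therefore $n_a$. Every proper subset containing $r$ has $\rho\ge K$. So the least value over all sets that separate terminals, which is the Steiner mincut value, is $\min_an_a$. Either quantity decides the instance.

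Now obtain $G_1$ from $G_0$ by adding a vertex $c$, an arc $r\to c$ of weight $\ell$, and arcs of weight $K$ from $c$ to all other vertices. A nonempty proper subset that contains $r$ or avoids $c$ has $\rho\ge K$. Any other set $X$ has value $\ell+\rho_{G_0}(X-c)$. Hence $\lambda=\ell$, and $r$ and $a$ are $K$-edge-connected if and only if $n_a=N$. Since $K\le(1+\epsilon)\lambda$, the second part follows.

\paragraph{Update time.}
Let $M$ be an $N\times N$ Boolean matrix. Under the OMv conjecture, answering $N$ online queries of the form ``is $u^\top Mv>0$?'' takes $N^{3-o(1)}$ total time~\cite{HKNS15}.

Use vertices $s$, $t$ and $x_i,z_i,a_i,b_i$ for $i\in[N]$. First insert $2N+1$ parallel arcs from $t$ to every other vertex, and as many from every other vertex to $s$. These arcs enter no set that contains $t$ and avoids $s$, and they give every other cut a value above $2N$. So the connectivity equals the maximum $(s,t)$-flow value of the remaining arcs, as long as that value is at most $2N$. Next insert $x_i\to z_k$ whenever $M_{ik}=1$.

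For the $j$th query $(u,v)$, insert $s\to a_j$ and $b_j\to t$. Also insert $a_j\to x_i$ whenever $u_i=1$, and $z_k\to b_j$ whenever $v_k=1$. Read the connectivity, and then insert $a_j\to t$ and $s\to b_j$.

Before query $j$, the paths $s\,a_i\,t$ and $s\,b_i\,t$ for $i<j$ form a maximum flow of value $2(j-1)$. In its residual graph, the only arc leaving such a vertex $b_i$ goes to $s$, and the only arc entering such a vertex $a_i$ comes from $t$. So an augmenting path at the time of reading must have the form $s\,a_j\,x_i\,z_k\,b_j\,t$. One exists exactly when $u^\top Mv>0$. There are $O(N^2)$ insertions and $\lambda\le2N$, which proves the third part. \qed

\section{Conclusion and Open Problems}

One arborescence and one residual graph describe all mincuts of a directed graph, and both can be found with polylogarithmically many max-flows. So, up to polylogarithmic factors, representing every directed mincut is no harder than maximum flow.

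The main question that we leave open is the same result for weighted vertex cuts. Our argument does not apply, because one separator vertex can feed many parts of a cut while being paid for only once. See~\cite{BCKP26} for recent structural work on vertex cuts in undirected graphs.

A second question concerns thresholds. Corollary~\ref{cor:static} handles $k=\lambda+1$, and Theorem~\ref{thm:limits} rules out general $k\le(1+\epsilon)\lambda$. Our results do not decide the case $k=\lambda+c$ for a constant $c\ge2$.

\appendix
\section{Applications}\label{sec:app}

We compute the directed cacti of $(G,r)$ and $(G^{\rev},r)$ as in Section~\ref{sec:cactus}. In each of the two graphs $D$, we find the live nodes and the strongly connected components (SCCs) in linear time.

\subsection{Proof of Corollary~\ref{cor:static}}

\paragraph{Components.}
By Lemma~\ref{lem:reach}, no member of $\M_r(G)$ separates $u$ from $v$ if and only if one of two cases holds: neither vertex is live, or both are live and $M(u)=M(v)$. The second case means that $u$ and $v$ are live and lie in the same SCC of $D$. This gives a partition of $V$. Its common refinement with the partition obtained from $G^{\rev}$ consists of the $(\lambda+1)$-edge-connected components.

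\paragraph{Arcs in mincuts.}
An arc $e=(u,v)$ enters a member of $\M_r(G)$ if and only if $v$ is live and $u\notin M(v)$. Apply the last assertion of Lemma~\ref{lem:rep} to $Z=\Reach(v)$. It shows that $u\in M(v)$ exactly when $v$ reaches $y_e$. The node $y_e$ always reaches $v$, through a tree arc of $P(e)$ incident to $v$. So the test is whether $v$ is live and lies in a different SCC from $y_e$. Mincuts containing $r$ are handled in $G^{\rev}$.

\paragraph{Augmentation.}
Frank~\cite{Fra92} proved that the minimum number of new arcs needed to make a directed graph $k$-edge-connected equals the maximum of $\sum_i(k-\rho(X_i))$. The maximum is taken over families of disjoint nonempty proper subsets $X_i$, in the graph and in its reverse. For $k=\lambda+1$ this number is $\max\{\nu(G),\nu(G^{\rev})\}$, where $\nu$ is the largest number of pairwise disjoint mincuts.

Let $a$ be the number of minimal members of $\M_r(G)$, and let $a(Y)$ be the number of them contained in $Y$. Consider a family of disjoint mincuts. If none of them contains $r$, the largest possible size is $a$. Otherwise exactly one contains $r$. It equals $V\setminus Y$ for some $Y\in\M_r(G^{\rev})$, the others lie inside $Y$, and the largest possible size is $1+a(Y)$. It suffices to consider maximal $Y$. By Lemma~\ref{lem:extreme}, all these numbers can be computed in linear time. The same applies to $\nu(G^{\rev})$.

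\paragraph{Listing.}
It suffices to list $\M_r(G)$. Each member is a subtree of $T$ and has a unique \emph{top} vertex closest to $r$. A vertex $u$ is the top of some member exactly when it is live and does not reach $\tau_u$. Since $\tau_u\to u$ is an arc of $D$, the SCCs identify these vertices.

Fix such a vertex $u$. We run a recursion on pairs $(Z,B)$ with three invariants:
\begin{itemize}
\item $Z$ is closed, and its trace is a single tree with top $u$;
\item $B$ contains $r$ and $\tau_u$, and it contains every node that reaches $B$;
\item $Z\cap B=\emptyset$.
\end{itemize}
The call $(Z,B)$ must list the mincuts $X$ with top $u$ such that $T[X]$ contains the trace of $Z$ and has no arc in $B$. Initially $Z=\Reach(u)$, and $B$ is the set of nodes that reach $r$ or $\tau_u$. By Lemma~\ref{lem:reach}, every mincut with top $u$ qualifies for this call.

If there is no tree arc $\tau_v\notin Z\cup B$ with $p(v)\in Z$, then $Z\cap V$ is the only qualifying mincut, and we output it. Otherwise we choose such an arc and make two calls:
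\[
(Z\cup\Reach(\tau_v),\ B)\qquad\text{and}\qquad(Z,\ B\cup\{x:\tau_v\in\Reach(x)\}).
\]
In the first call, $\Reach(\tau_v)$ avoids $B$ because $\tau_v\notin B$. Its trace is a tree that shares $p(v)$ with the trace of $Z$. In the second call, the new nodes avoid $Z$ because $Z$ is closed and $\tau_v\notin Z$. So the invariants hold in both calls. By Lemma~\ref{lem:reach}, the first call lists the qualifying mincuts that contain $v$, and the second lists those that do not.

Every leaf of the recursion outputs a mincut. Along one branch, each node joins $Z$ or $B$ at most once, and each tree arc is examined as a candidate at most once. Extending the sets by graph search, and undoing the changes when backtracking, gives delay $O(m+n\log n)$. \qed

\subsection{Proof of Corollary~\ref{cor:inc}}

While the connectivity is zero, we maintain the vertices that reach $r$ and the vertices reachable from $r$. This takes linear total time.

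Whenever the connectivity attains a new positive value $\lambda'$, we build both cacti for the current graph. Suppose that an arc $e=(u,v)$ with $v\ne r$ is then inserted. We add the node $y_e$, its at most four infinite arcs, and the arc $v\to y_e$ to $D$. This takes $O(\log n)$ time. The old flow is still maximum, since it saturates the source. So the new $D$ is the graph of Section~\ref{sec:closed} for the new input and the value $\lambda'$. Every set of value $\lambda'$ had that value before the insertion, so it is still connected in $T$. The reversed graph is updated in the same way.

By Lemma~\ref{lem:rep}, a cut of value $\lambda'$ survives if and only if one of the two cacti has a live vertex of $G$. The set of nodes that reach $r$ only grows, and we maintain it by backward search in linear total time per phase. When no live vertex remains, the connectivity is $\lambda'+1$, because one unit arc raises it by at most one. There are $\lambda$ rebuilds. Each uses fresh randomness and succeeds with high probability, which proves the corollary. \qed

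\end{document}
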